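\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf An $h$-function approach to the multidimensional sine kernel.}

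\vspace{28pt}
{\bf Abstract}

\vspace{12pt}
\parbox{13cm}{\small
We obtain the leading large gap asymptotics of the Fredholm determinant of the sine kernel on $\R^d$, in every dimension and for every convex gap. This determinant is the emptiness formation probability of the free Fermi gas. For a gap $R\Om$ its logarithm equals $-c_dR^{d+1}\int_\Om\dist(x,\partial\Om)\,\dd x+O(R^d\ln R)$, with an explicit constant $c_d$. For a ball this proves the decay law predicted by Torquato, Scardicchio and Zachary, with the constant found by Gouraud, Le Doussal and Schehr. For non-convex gaps the same expression remains an upper bound.}
\end{center}

\vspace{16pt}

\section*{Introduction}

In the ground state of a gas of free fermions, the probability that a given region contains no particle is a Fredholm determinant. On the line it is the determinant of the sine kernel, and its behaviour for a long interval has been studied since the work of Dyson \cite{Dyson}. The Gaussian decay and the logarithmic correction were established in \cite{Widom,DIZ}, and the constant term in \cite{Krasovsky,Ehrhardt,DIKZ}; see \cite{Forrester} for a survey. Gharakhloo, Its and Kozlowski \cite{GIK} extended the expansion to sine kernels with a general analytic phase.

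Much less is known in dimension $d\ge2$, where no Riemann--Hilbert problem is available for a general region. The trace asymptotics of Landau and Widom \cite{LW}, extended to all dimensions by Sobolev \cite{Sobolev}, apply to regular functions of the operator and exclude $\lambda\mapsto\ln(1-\lambda)$. Torquato, Scardicchio and Zachary \cite{TSZ} predicted, on heuristic and numerical grounds, that a ball of large radius $R$ is empty with probability about $\exp(-\kappa_dR^{d+1})$. The closest earlier work is that of Gouraud, Le Doussal and Schehr \cite{GLS}. They factorised this probability over angular momenta and found the value of $\kappa_d$ by an asymptotic computation at the physical level of rigour. Their method relies on rotation invariance. For planar Coulomb gases, holes of general shape can be treated by logarithmic potential theory \cite{AR,Charlier}, but the Fermi gas in $\R^d$ has no such description by a pair interaction. To our knowledge, no formula has been proposed for the decay rate of a general gap. We find and prove one for all convex gaps.

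Let us fix the setting. Denote by $B$ the open unit ball of $\R^d$ and by $v_d$ its volume. Let $S_\Om$ be the integral operator on $L^2(\Om)$ with kernel
\[
S(x,y)=\int_B\e^{i\xi\cdot(x-y)}\frac{\dd\xi}{(2\pi)^d}=\frac{J_{d/2}(|x-y|)}{(2\pi|x-y|)^{d/2}}\;.
\]
For $d=1$ this is $\sin(x-y)/\pi(x-y)$. Assume that
\begin{itemize}
\item $\Om\subset\R^d$ is non-empty, open and bounded;
\item $\Om$ is convex.
\end{itemize}
No smoothness of the boundary is required. Our main result, Theorem \ref{main}, states that as $R\to\infty$,
\[
\ln\det[I-S_{R\Om}]=-\frac{v_{d+1}}{(2\pi)^d}\,R^{d+1}\int_\Om\dist(x,\partial\Om)\,\dd x+O(R^d\ln R)\;.
\]
The upper bound holds without the second assumption. The lower bound can fail without it.

The proof has two steps that resemble those of \cite{GIK}, which in turn build on \cite{DIZ}. There, an $h$-function extracts the exponential growth from the problem. A differential identity is then integrated along a deformation that ends at a known determinant. Our first step works in $\R^d$ for a geometric reason: on \emph{every} chord of the unit ball, the function $\sqrt{1-|\xi|^2}$ equals the jump of the $h$-function of that chord. The resulting Fourier multiplier therefore moves all the supporting hyperplanes of the gap inwards at once, at unit speed. For the second step we shrink the gap to the empty set through its inner parallel sets. We do this for two auxiliary determinants which bound $\det[I-S_\Om]$ from either side, and whose logarithmic derivatives consist of an explicit term and a non-negative remainder. We also use finite propagation speed, in the manner of \cite{CGT}.

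Section \ref{sec:h} introduces the $h$-function and derives two operator inequalities from it. Section \ref{sec:det} contains the differential identity and the asymptotics of the determinant. Section \ref{sec:efp} gives the consequences for the Fermi gas, treats other Fermi seas and the largest eigenvalue, and shows that convexity cannot be dropped. Some elementary bounds on determinants are collected in the appendix.

\section{The $h$-function and two operator inequalities}\label{sec:h}

\subsection{The kernel and the concentration operators}

Throughout, $C$ and $c$ are positive constants that depend only on $d$ and may change from line to line. We write $|A|$ for the volume of a measurable set $A$, $\chi_A$ for its indicator, and $\|\phi\|_A$ for the norm in $L^2(A)$. The Fourier transform is $\hat\phi(\xi)=(2\pi)^{-d/2}\int\e^{-ix\cdot\xi}\phi(x)\dd x$, and $f(D)$ is the Fourier multiplier with symbol $f$.

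Let $P=\chi_B(D)$ and let $\cH=PL^2(\R^d)$ be the space of functions with spectrum in the unit ball. Define the operator $K_A=P\chi_AP$ on $\cH$. Then
\[
\langle K_A\phi,\phi\rangle=\|\phi\|_A^2\;,\qquad\langle(I-K_A)\phi,\phi\rangle=\|\phi\|_{\R^d\setminus A}^2\;.
\]
For bounded $A$, let $T_A:L^2(B)\to L^2(A)$ be the Hilbert--Schmidt operator with kernel $(2\pi)^{-d/2}\e^{ix\cdot\xi}$. We have $S_A=T_AT_A^*$, while $K_A$ is unitarily equivalent to $T_A^*T_A$. So $S_A$ and $K_A$ are trace class and have the same non-zero eigenvalues $\lambda_1\ge\lambda_2\ge\dots$. The elements of $\cH$ are entire, hence $\lambda_1<1$. We set
\[
\cD(A)=-\ln\det[I-S_A]=-\sum_j\ln(1-\lambda_j)\;,
\]
which is an increasing function of $A$. For bounded $f$,
\begin{equation}\label{trace}
\tr[f(D)K_A]=\frac{|A|}{(2\pi)^d}\int_Bf(\xi)\,\dd\xi\;.
\end{equation}

For a bounded open set $\Om$ we put
\[
\delta_\Om(x)=\dist(x,\R^d\setminus\Om)\;,\qquad r(\Om)=\max\delta_\Om\;,\qquad\Om_t=\{x:\delta_\Om(x)>t\}\;.
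\]
Thus $r(\Om)$ is the inradius, and the inner parallel set $\Om_t$ is empty for $t\ge r(\Om)$. The quantity that governs the asymptotics is
\[
M(\Om)=\int_\Om\delta_\Om(x)\,\dd x=\int_0^{r(\Om)}|\Om_t|\,\dd t\;.
\]

\subsection{The $h$-function}

For $k>0$ let $q(z)=(z-k)^{1/2}(z+k)^{1/2}$, cut along $[-k,k]$ and with $q(z)\sim z$ at infinity. The function
\[
h(z)=\tfrac i2\big(q(z)-z\big)
\]
is holomorphic and bounded on $\Cx\setminus[-k,k]$. Its boundary values $h_+$ from above and $h_-$ from below satisfy
\[
h_+(z)+h_-(z)=-iz\;,\qquad h_-(z)-h_+(z)=\sqrt{k^2-z^2}\;,\qquad z\in(-k,k)\;.
\]
It is the $h$-function of \cite[Section 1.2]{GIK} for the linear phase. For $t\ge0$ and real $z$ set
\begin{equation}\label{ndef}
n_t(z)=\e^{itz}\,\e^{2th_+(z)}=\e^{itq_+(z)}\;.
\end{equation}
Then
\begin{equation}\label{nprop}
n_t(z)=\e^{-t\sqrt{k^2-z^2}}\quad\text{for }|z|<k\;,\qquad|n_t(z)|=1\quad\text{for }|z|>k\;.
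\end{equation}

A chord of $B$ of length $2k$, parametrised by the signed distance $z$ from its midpoint, satisfies $1-|\xi|^2=k^2-z^2$. This leads us to the operator
\[
H=\sqrt{1-|D|^2}\quad\text{on }\cH\;,\qquad0\le H\le I\;.
\]
Since $2\int_B\sqrt{1-|\xi|^2}\,\dd\xi=v_{d+1}$, formula \eqref{trace} gives
\begin{equation}\label{cd}
2\tr[HK_A]=c_d\,|A|\;,\qquad c_d=\frac{v_{d+1}}{(2\pi)^d}\;.
\end{equation}

\subsection{The estimate outside a polytope}

\begin{lemma}\label{halfspace}
Let $\nu$ be a unit vector, $b\in\R$ and $t\ge0$. Then, for all $\phi\in\cH$,
\[
\|\e^{-tH}\phi\|_{\{x\cdot\nu\ge b-t\}}\le\|\phi\|_{\{x\cdot\nu\ge b\}}\;.
\]
\end{lemma}

\Proof The operator $H$ commutes with rotations and translations, so we may take $\nu=(1,0,\dots,0)$ and $b=0$. Take the Fourier transform in the last $d-1$ variables, with dual variable $\xi'$. The result vanishes for $|\xi'|>1$. For almost every $|\xi'|<1$ it is a function $u\in L^2(\R)$ of $x_1$ with spectrum in $[-k,k]$, where $k=\sqrt{1-|\xi'|^2}$. By \eqref{nprop}, $\e^{-tH}$ acts on $u$ as $n_t(D)$. By Plancherel's theorem in $\xi'$ it suffices to show that
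\begin{equation}\label{oned}
\|n_t(D)u\|_{(-t,\infty)}\le\|u\|_{(0,\infty)}\;.
\end{equation}

Write $u=u_-+u_+$ with $u_\pm$ supported in $\pm[0,\infty)$. Recall that a function in $L^2(\R)$ is supported in $(-\infty,0]$ if and only if its Fourier transform lies in the Hardy space $H^2$ of the upper half-plane. As $\e^{2th}$ is bounded and holomorphic there, $\e^{2th_+}\hat u_-$ lies in $H^2$. The factor $\e^{itz}$ in \eqref{ndef} translates to the left by $t$. Hence $n_t(D)u_-$ is supported in $(-\infty,-t]$, and $n_t(D)u=n_t(D)u_+$ on $(-t,\infty)$. Since $|n_t|\le1$ on $\R$, we obtain \eqref{oned}. \qed

\begin{prop}\label{outside}
Let $\Pi$ be a bounded intersection of $J$ open half-spaces. Then, for all $t\ge0$,
\[
\e^{-tH}(I-K_{\Pi_t})\,\e^{-tH}\le J\,(I-K_\Pi)\;.
\]
\end{prop}

\Proof Write $\Pi=\bigcap_j\{x\cdot\nu_j<b_j\}$ with unit vectors $\nu_j$. The complement of $\Pi_t$ is the union of the half-spaces $\{x\cdot\nu_j\ge b_j-t\}$. By Lemma \ref{halfspace}, the squared norm of $\e^{-tH}\phi$ on each of them is at most $\|\phi\|^2_{\R^d\setminus\Pi}$. Summing over $j$ gives the claim. \qed

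\subsection{The estimate inside the gap}

The next bound goes in the opposite direction and needs no convexity.

\begin{prop}\label{inside}
Let $\Om$ be open and bounded, and let $L=K_\Om(I-K_\Om)^{-1}$. Then, for all $t\ge0$,
\[
\cosh(tH)\,K_{\Om_t}\cosh(tH)\le L\;.
\]
\end{prop}

\Proof The function $m_t(\zeta)=\cos\big(t\sqrt{\zeta\cdot\zeta-1}\big)$ is entire on $\Cx^d$. For $w=\zeta\cdot\zeta-1$ one has
\[
(\operatorname{Im}\sqrt w\,)^2=\tfrac12(|w|-\operatorname{Re}w)\le|\operatorname{Im}\zeta|^2+1\;,
\]
so $|m_t(\zeta)|\le\e^t\e^{t|\operatorname{Im}\zeta|}$. By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Hormander}, $m_t(D)$ is the convolution with a distribution supported in $t\overline B$. Consequently, if $f\in L^2(\R^d)$ vanishes on $\Om$, then $m_t(D)f$ vanishes on $\Om_t$. Furthermore, $m_t(D)$ equals $\cosh(tH)$ on $\cH$, and it is a contraction on $\cH^\perp$.

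Let $\phi\in\cH$ and write $K=K_\Om$. Set
\[
g=(I-K)^{-1}\phi\in\cH\;,\qquad\psi=(I-P)\chi_\Om g=\chi_\Om g-Kg\;.
\]
Then $\psi\in\cH^\perp$, and $\psi=g-Kg=\phi$ on $\Om$. Also
\[
\|\psi\|^2=\langle Kg,g\rangle-\|Kg\|^2=\langle L\phi,\phi\rangle\;.
\]
Therefore
\[
\|\cosh(tH)\phi\|_{\Om_t}^2=\|m_t(D)\psi\|_{\Om_t}^2\le\|\psi\|^2=\langle L\phi,\phi\rangle\;,
\]
as required. \qed

\section{The determinant}\label{sec:det}

Propositions \ref{outside} and \ref{inside} hold for all $t$ simultaneously. Integrating them in $t$ produces two operators whose determinants can be estimated through a differential identity.

\subsection{A differential identity along the inner parallel sets}

Let $\Om$ be open and bounded, with inradius $r$. Let $N\ge0$ be a bounded operator on $\cH$. For $s,t\in[0,r]$ define
\begin{equation}\label{Gdef}
W_t=(2N)^{1/2}K_{\Om_t}(2N)^{1/2}\;,\qquad G_\pm(s)=I\pm\int_s^r\e^{\pm(t-s)N}\,W_t\,\e^{\pm(t-s)N}\,\dd t\;.
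\end{equation}
Since $0\le W_t\le2N$, we have
\begin{equation}\label{Gorder}
G_+(s)\ge I\;,\qquad\e^{-2(r-s)N}\le G_-(s)\le I\;.
\end{equation}
In particular, both operators have uniformly bounded inverses.

\begin{lemma}\label{diffid}
Outside a countable set of values of $s$,
\begin{equation}\label{identity}
-\partial_s\ln\det G_\pm(s)=\pm\tr W_s\;\pm\;\tr\big[(I-G_\pm^{-1}(s))(2N-W_s)\big]\;.
\end{equation}
The last term, taken with its sign, is non-negative. Hence
\begin{equation}\label{integrated}
\ln\det G_\pm(0)\ge\pm2\int_0^r\tr[NK_{\Om_t}]\,\dd t\;.
\end{equation}
\end{lemma}

\Proof The family $K_{\Om_t}$ is decreasing. By \eqref{trace}, it is continuous in trace norm at every continuity point of $t\mapsto|\Om_t|$, so outside a countable set. Fix a sign and write $G=G_\pm(s)$ and $X=G-I$. The map $s\mapsto X$ is Lipschitz in trace norm. At the continuity points it is differentiable and satisfies the Lyapunov equation
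\[
-\partial_sX=\pm\,(W_s+NX+XN)\;.
\]
Put $Y=I-G^{-1}=G^{-1}X=XG^{-1}$, which is trace class. By cyclicity of the trace,
\[
\tr[G^{-1}W_s]=\tr W_s-\tr[YW_s]\;,\qquad\tr[G^{-1}(NX+XN)]=2\tr[YN]\;.
\]
As $\partial_s\ln\det G=\tr[G^{-1}\partial_sX]$, this proves \eqref{identity}.

By \eqref{Gorder} we have $\pm Y\ge0$. Also $2N-W_s\ge0$, and the product of two non-negative operators has non-negative trace. Finally, $\ln\det G$ is Lipschitz in $s$ and vanishes at $s=r$. Integrating \eqref{identity} over $[0,r]$ gives \eqref{integrated}. \qed

\subsection{Asymptotic behaviour of $\det[I-S_\Om]$}

\begin{theorem}\label{main}
Let $d\ge1$ and $c_d=v_{d+1}/(2\pi)^d$. There is a constant $C$, depending only on $d$, such that the following holds for every non-empty bounded open set $\Om\subset\R^d$.

\smallskip\noindent{\rm(i)} One has
\[
\ln\det[I-S_\Om]\le-c_d\,M(\Om)+C\,|\Om|\ln\big(\e+r(\Om)\big)\;.
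\]
{\rm(ii)} If $\Om$ is convex and $\ell=\ln(\e+\diam\Om)$, then
\[
\ln\det[I-S_\Om]\ge-c_d\,M(\Om)-C\,\ell\,|\Om+\ell B|\;.
\]
In particular, for fixed convex $\Om$ and $R\to\infty$,
\begin{equation}\label{asymp}
\ln\det[I-S_{R\Om}]=-c_d\,R^{d+1}\int_\Om\dist(x,\partial\Om)\,\dd x+O(R^d\ln R)\;.
\end{equation}
\end{theorem}

\Proof

\smallskip\noindent\emph{Step 1: comparison with $G_+$.} Write $K=K_\Om$, $L=K(I-K)^{-1}$ and $r=r(\Om)$. Take $N=H$ in \eqref{Gdef}. By \eqref{integrated} and \eqref{cd},
\begin{equation}\label{Gplus}
\ln\det G_+(0)\ge c_d\int_0^r|\Om_t|\,\dd t=c_d\,M(\Om)\;.
\end{equation}
We have $\e^{tH}=2\cosh(tH)-\e^{-tH}$. Together with Proposition \ref{inside}, this gives for $\phi\in\cH$
\[
\|\e^{tH}\phi\|^2_{\Om_t}\le8\,\|\cosh(tH)\phi\|^2_{\Om_t}+2\,\|\e^{-tH}\phi\|^2_{\Om_t}\le8\,\langle L\phi,\phi\rangle+2\,\|\e^{-tH}\phi\|^2_\Om\;.
\]
Replace $\phi$ by $(2H)^{1/2}\phi$ and integrate over $t\in[0,r]$. We find
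\[
G_+(0)\le I+16\,r\,H^{1/2}LH^{1/2}+2Z\;,\qquad Z=2\int_0^rH^{1/2}\e^{-tH}K\,\e^{-tH}H^{1/2}\,\dd t\;.
\]
Here $\tr Z=\tr[K(I-\e^{-2rH})]\le\tr K$. By \eqref{facts} and $\|H\|\le1$,
\[
\ln\det G_+(0)\le\ln\det[I+16rL]+2\tr K\;.
\]
The eigenvalues of $I+16rL$ satisfy $1+16r\lambda_j/(1-\lambda_j)\le(1+16r\lambda_j)/(1-\lambda_j)$. With \eqref{Gplus} we conclude that
\begin{equation}\label{step1}
c_d\,M(\Om)\le\cD(\Om)+\ln\det[I+16\,r(\Om)K_\Om]+2\tr K_\Om\;.
\end{equation}

\smallskip\noindent\emph{Step 2: proof of {\rm(i)}.} Let $\tau=\ln(\e+16r)$ and $\Om'=\Om_\tau$. Then $\Om'+\tau B\subset\Om$ and $r(\Om')\le r$. Also $\delta_{\Om'}\ge\delta_\Om-\tau$, so that
\[
M(\Om')\ge M(\Om)-\tau|\Om|\;.
\]
If $\Om'$ is empty, then $M(\Om)\le\tau|\Om|$ and (i) follows from $\cD\ge0$. Otherwise apply \eqref{step1} to $\Om'$. By Lemma \ref{cover} and \eqref{trace}, its last two terms are at most $C\tau|\Om|$. Hence
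\[
\cD(\Om)\ge\cD(\Om')\ge c_d\,M(\Om)-C\tau|\Om|\;,
\]
which proves (i).

\smallskip\noindent\emph{Step 3: comparison with $G_-$ for a polytope.} Let $\Pi$ be a non-empty bounded intersection of $J$ open half-spaces. Now write $K=K_\Pi$ and $r=r(\Pi)$. Take $N=H+r^{-1}I$ in \eqref{Gdef}, with $\Pi$ in place of $\Om$. By \eqref{integrated}, \eqref{cd} and $K_{\Pi_t}\le K$,
\begin{equation}\label{Gminus}
-\ln\det G_-(0)\le c_d\,M(\Pi)+2\tr K\;.
\end{equation}
We have $\int_0^\infty2N\e^{-2tN}\dd t=I$, and $K_{\Pi_t}=0$ for $t\ge r$. Thus Proposition \ref{outside} yields
\[
G_-(0)=2N^{1/2}\bigg(\int_0^\infty\e^{-2t/r}\,\e^{-tH}(I-K_{\Pi_t})\,\e^{-tH}\,\dd t\bigg)N^{1/2}\le Jr\,N^{1/2}(I-K)N^{1/2}\;.
\]

Let $1-\mu_1\ge1-\mu_2\ge\dots$ be the eigenvalues of the non-negative trace class operator $I-G_-(0)$, so that $0<\mu_j\le1$. Let $V_j$ be the span of the first $j$ eigenvectors of $K$. For $\psi=N^{-1/2}\phi$ with $\phi\in V_j$, the last display gives
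\[
\langle G_-(0)\psi,\psi\rangle\le Jr(1-\lambda_j)\|\phi\|^2\le Jr\|N\|(1-\lambda_j)\|\psi\|^2\;.
\]
Since $r\|N\|\le1+r$, the min-max principle shows that
\[
\mu_j\le a\,(1-\lambda_j)\;,\qquad a=J(1+r)\;.
\]
Consequently,
\[
\frac1{1-\lambda_j}=1+\frac{\lambda_j}{1-\lambda_j}\le1+\frac{a\lambda_j}{\mu_j}\le\frac{1+a\lambda_j}{\mu_j}\;.
\]
Take logarithms, sum over $j$ and use \eqref{Gminus}. This gives
\begin{equation}\label{step3}
\cD(\Pi)\le c_d\,M(\Pi)+2\tr K_\Pi+\ln\det\big[I+J(1+r(\Pi))K_\Pi\big]\;.
\end{equation}

\smallskip\noindent\emph{Step 4: proof of {\rm(ii)}.} Assume that $0\in\Om$ and put $\Delta=\e+\diam\Om$, so that $\ell=\ln\Delta$. The support function $\sigma(\nu)=\sup_{x\in\Om}x\cdot\nu$ is bounded by $\Delta$ on the unit sphere and is $\Delta$-Lipschitz. Choose unit vectors $\nu_1,\dots,\nu_J$, with $J\le C\Delta^{d-1}$, such that every unit vector is within distance $1/(4\Delta)$ of one of them. Set
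\[
\Pi=\bigcap_j\{x\cdot\nu_j<\sigma(\nu_j)\}\supset\Om\;.
\]
Let $x\in\Pi$ be non-zero. Taking $\nu_j$ nearest to $x/|x|$ gives $|x|/2\le x\cdot\nu_j<\Delta$, so $|x|<2\Delta$. For any unit vector $\nu$ and the nearest $\nu_j$, it follows that
\[
x\cdot\nu\le x\cdot\nu_j+\tfrac12<\sigma(\nu_j)+\tfrac12\le\sigma(\nu)+\tfrac34\;.
\]
Thus $\Pi\subset\Om+B$. For an open convex set one has $\delta_\Om(x)=\inf_{|\nu|=1}(\sigma(\nu)-x\cdot\nu)_+$. Applying this to both $\Om$ and $\Pi$ shows that $\delta_\Pi\le\delta_\Om+1$. Hence
\[
M(\Pi)\le M(\Om)+|\Om+B|\;,\qquad\ln\big(\e+J(1+r(\Pi))\big)\le C\ell\;.
\]
Now \eqref{step3}, Lemma \ref{cover} and \eqref{trace} give
\[
\cD(\Om)\le\cD(\Pi)\le c_d\,M(\Om)+C\ell\,|\Om+C\ell B|\;.
\]
Finally, $\Om+C\ell B\subset C(\Om+\ell B)$ for $C\ge1$, because $\Om$ is convex and contains $0$. This proves (ii).

Formula \eqref{asymp} follows from (i), (ii) and $M(R\Om)=R^{d+1}M(\Om)$. \qed

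\begin{rem}\rm
The bounds are uniform, so the shape of the gap may vary. A convex set $\Om$ of inradius $r$ satisfies $|\Om_t|\ge(1-t/r)^d|\Om|$ for $t<r$, and $|\Om+\ell B|\le(1+\ell/r)^d|\Om|$. Both follow by dilating $\Om$ about the centre of an inscribed ball. The first gives $M(\Om)\ge r|\Om|/(d+1)$. So the relative error in Theorem \ref{main} is $O(\ell/r)$ whenever $r\ge\ell$, which covers very elongated gaps.
\end{rem}

\section{Emptiness formation probability in the free Fermi gas}\label{sec:efp}

Consider spinless free fermions in $\R^d$, in the ground state in which all momenta in a bounded open set $\Lambda$ are occupied. The positions form a determinantal point process whose kernel is that of $\chi_\Lambda(D)$. The probability that a bounded region $\Om$ is empty is therefore
\[
\cP(\Om,\Lambda)=\det\big[I-\chi_\Om\,\chi_\Lambda(D)\,\chi_\Om\big]\;.
\]
For the isotropic gas with Fermi momentum $k_F$ one has $\Lambda=k_FB$ and $\cP(\Om,k_FB)=\det[I-S_{k_F\Om}]$. This is the Fermi-sphere process of \cite{TSZ}.

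\subsection{Explicit decay rates}

The first constants are $c_1=1/2$, $c_2=1/(3\pi)$ and $c_3=1/(16\pi)$.

\begin{cor}\label{ball}
{\rm(i)} As $k_FR\to\infty$,
\[
\ln\cP(RB,k_FB)=-\kappa_d\,(k_FR)^{d+1}+O\big((k_FR)^d\ln(k_FR)\big)\;,\qquad\kappa_d=\frac2{(d+1)\,(d+1)!}\;.
\]
{\rm(ii)} Let $\Om$ be a bounded open convex set that is not a ball, and let $\Om^*$ be a ball of the same volume. Then $\cP(\Om^*,k_FB)<\cP(\Om,k_FB)$ for all sufficiently large $k_F$.
\end{cor}

\Proof Part (i) follows from \eqref{asymp}, $M(B)=v_d/(d+1)$ and $v_dv_{d+1}=2(2\pi)^d/(d+1)!$.

For (ii), let $\rho$ be the radius of $\Om^*$. Since $\Om_t+tB\subset\Om$, the Brunn--Minkowski inequality gives $|\Om_t|\le v_d(\rho-t)^d=|\Om^*_t|$ for $t<r(\Om)$. As $\Om$ is not a ball, $r(\Om)<\rho$. Hence $M(\Om)<M(\Om^*)$, and \eqref{asymp} applies. \qed

The constant $\kappa_d$ is the one found in \cite{GLS}. For $d=1$ it gives the classical term $-(k_FR)^2/2$.

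Other shapes are as easy to evaluate. If all facets of a polytope touch one inscribed ball of radius $r$, its inner parallel sets are homothetic to it, and $M(\Om)=r|\Om|/(d+1)$. For a rectangle one integrates $|\Om_t|$ directly. With $k_F=1$ and $R\to\infty$ we obtain the following leading terms of $-\ln\cP$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
\hline
gap & leading term\\
\hline
disc of radius $R$ & $R^3/9$\\
rectangle with sides $\alpha R\ge\beta R$ & $\beta^2(3\alpha-\beta)R^3/(36\pi)$\\
ball of radius $R$ in $\R^3$ & $R^4/48$\\
cube of side $R$ in $\R^3$ & $R^4/(128\pi)$\\
\hline
\end{tabular}
\end{center}

It was observed in \cite{TSZ} that the exponent $d+1$ is that of a Poisson process in one more dimension. Theorem \ref{main} identifies the corresponding region. To leading exponential order, $\cP(\Om,k_FB)$ is the probability that a Poisson process of intensity $c_dk_F^{d+1}$ on $\R^{d+1}$ has no point in $\{(x,t):0<t<\delta_\Om(x)\}$.

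\subsection{Other Fermi seas}

The non-zero eigenvalues of $\chi_\Om\chi_\Lambda(D)\chi_\Om$ are the squared singular values of the kernel $(2\pi)^{-d/2}\e^{ix\cdot\xi}$ on $\Om\times\Lambda$. So $\cP$ is decreasing in each argument and is unchanged when either set is translated. For every invertible matrix $A$,
\begin{equation}\label{symm}
\cP(\Om,\Lambda)=\cP(\Lambda,\Om)\;,\qquad\cP(\Om,A\Lambda)=\cP(A^{T}\Om,\Lambda)\;.
\end{equation}

\begin{cor}
Let $\Om$ and $\Lambda$ be non-empty, bounded and open, and let $R\to\infty$.

\smallskip\noindent{\rm(i)} If $\Om$ is convex and $\Lambda=AB$ is an ellipsoid, then $\ln\cP(R\Om,\Lambda)=-c_d\,M(A^T\Om)R^{d+1}+O(R^d\ln R)$.

\smallskip\noindent{\rm(ii)} If $\Om=AB$ is an ellipsoid and $\Lambda$ is convex, then $\ln\cP(R\Om,\Lambda)=-c_d\,M(A^T\Lambda)R^{d+1}+O(R^d\ln R)$.

\smallskip\noindent{\rm(iii)} In all cases, $-R^{-d-1}\ln\cP(R\Om,\Lambda)$ stays between two positive constants for large $R$.
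\end{cor}

\Proof Parts (i) and (ii) follow from \eqref{symm} and \eqref{asymp}. For (iii), place each of the two sets between two balls and use monotonicity together with Corollary \ref{ball}. \qed

In particular, the emptiness probability of a ball is given by the same functional $M$, evaluated on the Fermi sea, whenever the latter is convex.

\subsection{The largest eigenvalue and the role of convexity}

The estimates of Section \ref{sec:h} also determine the exponential order of $1-\lambda_1$. Precise asymptotics are classical for an interval \cite{Fuchs} and for a ball \cite{Slepian}. For a convex set the exponent depends only on the inradius.

\begin{prop}\label{top}
Let $\Om$ be bounded, open and convex, with inradius $r\ge2$. Then
\[
\frac{\e^{-2r}}{d+1}\le1-\lambda_1\le C\,r^{d/2}\,\e^{-2r}\;.
\]
\end{prop}

\Proof Let $\sigma$ be the support function of $\Om$ and let $t>r$. The closed half-spaces $\{x\cdot\nu\le\sigma(\nu)-t\}$, $|\nu|=1$, have empty intersection. Those with $\pm\nu$ along the coordinate axes have bounded intersection, so by compactness finitely many already have no common point. By Helly's theorem, at most $d+1$ of them suffice. Their complements cover $\R^d$, and Lemma \ref{halfspace} gives
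\[
\e^{-2t}\|\phi\|^2\le\|\e^{-tH}\phi\|^2\le(d+1)\,\|\phi\|^2_{\R^d\setminus\Om}\;,\qquad\phi\in\cH\;.
\]
Letting $t$ decrease to $r$ proves the lower bound.

For the upper bound assume that $rB\subset\Om$ and take $t=r-1$, so that $B\subset\Om_t$. Let $\hat\phi$ be the $L^2$-normalised indicator of $\{|\xi|\le r^{-1/2}\}$. On this set we have $t\sqrt{1-|\xi|^2}\ge r-2$, and $\cos(x\cdot\xi)\ge1/2$ for $x\in B$. Hence $\cosh(tH)\phi\ge c\,r^{-d/4}\e^r$ on $B$. Proposition \ref{inside} then gives $\lambda_1/(1-\lambda_1)\ge c\,r^{-d/2}\e^{2r}$. \qed

We use this to show that \eqref{asymp} fails for some smooth non-convex gaps.

\begin{prop}\label{shell}
For all sufficiently small $\varepsilon>0$, the shell $\Sigma=\{\varepsilon<|x|<1\}$ satisfies
\[
\liminf_{R\to\infty}R^{-d-1}\,\cD(R\Sigma)>c_d\,M(\Sigma)\;.
\]
\end{prop}

\Proof We have $\delta_\Sigma(x)\le\min(|x|,1-|x|)$ on $B$. So $M(\Sigma)\le M(B)-\gamma$, with $\gamma>0$ independent of $\varepsilon$. Fix $\eta>0$ with $2\eta^d<c_d\gamma$, and let $\varepsilon\le\eta\,\e^{-1-3/(2\eta)}$.

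Since $I-K_{R\Sigma}=I-K_{RB}+K_{\varepsilon RB}$, Proposition \ref{top} and \eqref{facts} give, for $R\ge2$,
\[
\cD(RB)-\cD(R\Sigma)\le\ln\det\big[I+(d+1)\e^{2R}K_{\varepsilon RB}\big]\;.
\]
Apply Lemma \ref{taylor} with $\rho=\varepsilon R$ and $n=\lceil\eta R\rceil$. Then $(\e\rho/n)^{2n}\le\e^{-3R}$, so the right-hand side is at most $(2\eta^d+o(1))R^{d+1}$. By \eqref{asymp} for the ball, the lower limit in the statement is at least $c_dM(B)-2\eta^d$. This exceeds $c_dM(\Sigma)$. \qed

\begin{rem}\rm
We have not determined the limiting rate for non-convex gaps. Theorem \ref{main} only places it between $c_dM(\Om)$ and the value of $c_dM$ on the convex hull of $\Om$. Nor have we determined the second term in \eqref{asymp}. The error bound is not optimal for $d=1$, where that term is $-\frac14\ln R$.
\end{rem}

\appendix

\section{Elementary bounds on determinants}

Let $X$ and $Y$ be non-negative trace class operators, and let $U$ be bounded. By the min-max principle, $\det[I+X]$ is increasing in $X$. Moreover,
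\begin{equation}\label{facts}
\begin{gathered}
\det[I+U^*XU]\le\det\big[I+\|U\|^2X\big]\;,\qquad\det[I+X+Y]\le\det[I+X]\,\det[I+Y]\;,\\
\ln\det[I+Y]\le\tr Y\;.
\end{gathered}
\end{equation}
The first inequality holds because $U^*XU$ and $X^{1/2}UU^*X^{1/2}$ have the same non-zero eigenvalues. The second follows from the first, applied to $Y$ with $U=(I+X)^{-1/2}$. The third is $\ln(1+y)\le y$.

\begin{lemma}\label{taylor}
Let $A$ be contained in a closed ball of radius $\rho$. Then, for every $a>0$ and every integer $n\ge1$,
\[
\ln\det[I+aK_A]\le n^d\ln(1+a)+a\,(\e\rho/n)^{2n}\tr K_A\;.
\]
\end{lemma}

\Proof Translate the centre of the ball to the origin. In the kernel of $T_A$, replace $\e^{ix\cdot\xi}$ by its Taylor polynomial of degree $n-1$ in $x\cdot\xi$. The new operator has rank at most $n^d$. The error in the exponential is at most $\rho^n/n!\le(\e\rho/n)^n$. So the squared Hilbert--Schmidt distance between the two operators is at most $(\e\rho/n)^{2n}\tr K_A$, and this distance bounds $\sum_{j>n^d}\lambda_j$. Now use $\ln(1+a\lambda_j)\le\ln(1+a)$ for $j\le n^d$, and $\ln(1+a\lambda_j)\le a\lambda_j$ for $j>n^d$. \qed

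\begin{lemma}\label{cover}
Let $A$ be bounded and measurable, and let $\tau\ge1$. Then, for $0\le a\le\e^\tau$,
\[
\ln\det[I+aK_A]\le C\,\tau\,|A+\tau B|\;.
\]
\end{lemma}

\Proof Tile $\R^d$ by cubes of diameter $\tau/2$. The cubes $Q$ that meet $A$ lie in $A+\tau B$, so there are at most $C\tau^{-d}|A+\tau B|$ of them. We have $K_A\le\sum_QK_Q$. By \eqref{facts} it is enough to show that $\ln\det[I+\e^\tau K_Q]\le C\tau^{d+1}$. This is Lemma \ref{taylor} with $\rho=\tau/4$ and $n=\lceil2\tau\rceil$, since then $\e\rho/n\le\e/8<\e^{-1}$ and $\tr K_Q\le C\tau^d$. \qed

\end{document}
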